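# Sampling analytic Gibbs measures in time polylogarithmic in the inverse temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi$ be real analytic on the cube $[-1,1]^d$. We show that the measure proportional to $e^{-n\Phi}$ can be sampled, and its normalising constant computed, with $O(\log n)^d$ evaluations of $\Phi$ and $(\log n)^{O(d)}$ bit operations. The minimisers need not be known, nondegenerate or isolated. The number of evaluations is optimal up to a factor $\log\log n$. The best previous bounds for unknown modes were polynomial in $n$ and assumed nondegenerate critical points. We also attain the optimal rates for $C^q$ potentials in nearly linear time, answering a question of Holzmüller and Bach, and we compute volumes of basic semialgebraic sets to high precision in singly exponential time. The main step is a growth bound for Picard–Fuchs systems, obtained from Hodge theory.

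## 1. Introduction

### 1.1 The problem and previous results

Bayesian posteriors with small noise or large data, and Gibbs measures at low temperature, have the form $\pi_n\propto e^{-n\Phi_n}\pi_0$ with $n$ large. How must the cost of sampling grow with $n$? The best results I know are the following.

**Known modes.** Schillings, Sprungk and Wacker [SSW] showed that Laplace proposals are robust as $n\to\infty$ for one nondegenerate mode. Egéa, Gu, Rudolf and Sprungk [EGRS] extended this to finitely many known nondegenerate modes. Under a strong Gaussian tail condition, their independent Metropolis–Hastings chain has spectral gap $1-O(n^{-1/2+\delta})$. They leave open unknown modes, weaker tails and the large data limit.

**Unknown modes.** For potentials with nondegenerate critical points and wells of comparable mass, annealed sequential Monte Carlo has cost of order $n^4$ [HIS]. Annealed importance sampling has cost of order $n^2\varepsilon^{-2}$ at accuracy $\varepsilon$ [AIJSW, So2]. Polynomial bounds for tempering chains are in [So1].

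**Finite smoothness.** Holzmüller and Bach [HB] proved that the optimal error from $M$ deterministic evaluations of a potential with $C^q$ norm at most $B$ is $\Theta_{q,d}(BM^{-q/d})$. Their algorithm with this rate takes time $O(M^q)$. They ask whether a polynomial running time of fixed order is possible.

**Volumes.** Lairez, Mezzarobba and Safey El Din [LMS] compute $p$ bits of the volume of a *fixed* basic semialgebraic set in time nearly linear in $p$. As a function of the set, they bound only the algebraic subroutines, conditionally on a conjecture of Dimca.

### 1.2 New results

For $V:[-1,1]^d\to\mathbb R$, put $Z(V)=\int_{[-1,1]^d}e^{-V}$ and $\pi_V=e^{-V}/Z(V)$. An **$\varepsilon$-sampler** produces independent draws from a density $\nu$ with
$$e^{-\varepsilon}\le \pi_V/\nu\le e^{\varepsilon}\quad\text{on the whole cube},$$
and makes no further evaluations of $V$. Our samplers use fair bits to choose a dyadic box, and the sample is a uniform point of that box. They can also evaluate $\log\nu$ to any precision, with polynomial overhead.

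Time means bit operations, in expectation for samplers. An evaluation returns the value at a rational point to a requested number of bits. Constants in $O(\cdot)$ are absolute unless subscripted.

For $0<\tau\le1$ and $B\ge2$, let $\mathcal A(\tau,B)$ be the set of real functions on the cube that extend holomorphically, with modulus at most $B$, to
$$\{z\in\mathbb C^d:\operatorname{dist}(z_i,[-1,1])<\tau\text{ for all }i\}.$$

**Theorem 1 (analytic potentials).** Let $0<\varepsilon\le\frac12$ and $\ell=\tau^{-1}\big(\log(B/\varepsilon)+d\log(2/\tau)\big)$.

(a) From the values of $V\in\mathcal A(\tau,B)$ at $O(\ell)^d$ fixed points, one can deterministically compute $\log Z(V)$ to within $\varepsilon$ in time $\ell^{O(d)}$. The same values give an $\varepsilon$-sampler with time $\ell^{O(d)}$ per draw.

(b) Let $B$ be large in terms of $d$. Any randomised adaptive algorithm that samples within total variation distance $\frac12$ of $\pi_V$ for every $V\in\mathcal A(\tau,B)$ needs at least $c_d(\log B)^d/\log\log B$ exact evaluations in the worst case.

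For $V=n\Phi$ we have $B=O(n)$. The worst-case cost of low-temperature sampling is therefore $(\log n)^{\Theta(d)}$. The minimisers may form manifolds or singular varieties, as they do in underdetermined inverse problems and neural networks.

**Corollary 2 (posteriors on $\mathbb R^d$).** Let $\pi_n=Z_n^{-1}e^{-n\Phi_n}\pi_0$, where $\pi_0=\mathcal N(0,I)$ and $\Phi_n\ge0$. Suppose that for given $a,K\ge2$:

1. for every $R\ge2$, $\Phi_n$ is holomorphic and bounded by $\exp(R^a)$ on the coordinatewise complex $R^{-a}$-neighbourhood of $[-R,R]^d$;
2. some unknown point $x_0\in[-K,K]^d$ satisfies $n(\Phi_n(x_0)-\inf\Phi_n)\le K$.

Let $0<\varepsilon\le\frac12$. In time $(d+K+\log(n/\varepsilon))^{O_a(d)}$ one can compute $\log Z_n$ to within $\varepsilon$ and construct a proposal $\nu$ with $\pi_n\le e^\varepsilon\nu$ on all of $\mathbb R^d$. Given Gaussian variates, each draw from $\nu$ has the same cost.

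With this proposal, independent Metropolis–Hastings has spectral gap at least $e^{-\varepsilon}$ [EGRS, Prop. 4.2]. Importance sampling has efficiency $(1+\chi^2(\pi_n\|\nu))^{-1}\ge e^{-\varepsilon}$. Rejection sampling gives exact draws with acceptance probability at least $e^{-3\varepsilon}$. One may take $\varepsilon=n^{-c}$ for any fixed $c$ and keep polylogarithmic cost.

The potential may depend on $n$, so the large data limit is covered. Condition 1 holds, for example, for least squares with bounded data and a polynomial forward map or a fixed tanh network. Condition 2 holds if a global minimiser lies in $[-K,K]^d$.

**Theorem 3 (finite smoothness).** Let $q\ge2$, $B\ge2$, $\|V\|_{C^q}\le B$ and $M\ge q^d$. From at most $M$ evaluations at fixed points one obtains $\log Z(V)$ to within $\varepsilon$, and an $\varepsilon$-sampler, with
$$\varepsilon=O_{q,d}(BM^{-q/d}).$$
The time is $M\,q^{O(d)}\log^{O(1)}(BM)$, and then $q^{O(d)}\log^{O(1)}(BM)$ per draw.

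This is the optimal rate of [HB]. The time is nearly linear in $M$ for fixed $q,d$, and is always $(M\log B)^{O(1)}$. Holzmüller and Bach would ideally also have no dependence on $B$. Our bit count retains a polylogarithmic one.

These results rest on the next theorem. A polynomial has **size** at most $L$ if its coefficients are (Gaussian) integers of modulus at most $2^L$ divided by a common positive integer at most $2^L$.

**Theorem 4 (polynomial potentials).** Let $P\in\mathbb Q[x_1,\dots,x_d]$ have size at most $L$ and degree at most $D$, where $D\ge2$. Then $\log Z(P)$ can be computed deterministically to within $2^{-p}$ in time
$$D^{O(d)}(L+p)^{O(1)}.$$
There is a $2^{-p}$-sampler with the same time per draw.

This bound has the same form as the classical one for merely minimising $P$ [Re].

**Theorem 5 (volumes).** Let $S=\{x\in[-1,1]^d:g_1(x)\ge0,\dots,g_J(x)\ge0\}$, where the $g_j\in\mathbb Z[x]$ have size at most $L$ and degree at most $D$, with $D\ge2$. Then $\operatorname{vol}S$ can be computed to within $2^{-p}$ in time $D^{O(d+J)}(L+p)^{O(1)}$, and also in time $(d+J+D+L+p)^{O(d)}$.

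These are complexity theorems. The exponents are not optimised, and I do not claim that the algorithms are practical. Unlike Laplace bounds for known modes, the costs are exponential in $d$. Theorem 1(b) shows that the exponent of $\log n$ must grow linearly with $d$.

### 1.3 Method

We reduce everything to integrals $\int_{\mathbb R^m}x^\gamma e^{-F}dx$ with $F$ homogeneous, and deform $\sum x_i^N$ into $F$. Along the deformation, finitely many moments satisfy a linear differential equation, which we solve by Taylor series. Sertöz [Se] uses such deformations to compute periods. Taylor continuation is classical [vdH].

The difficulty is stability. The coefficients of the equation can have size $2^L$, so Gronwall's inequality allows errors to grow by a factor $\exp(2^L)$. At low temperature this would require polynomially many digits in $n$. Proposition 6 shows that *every* solution grows by a factor at most $2^{\mathrm{poly}}$. Its proof combines a classical curvature estimate with a quantitative comparison between the Hodge norm and the coordinates used by the algorithm.

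## 2. A growth bound for Picard–Fuchs systems

Let $m,N\ge4$ be even. Let $F\in\mathbb Q(i)[x_1,\dots,x_m]$ be a form of degree $N$ and size at most $L$. Put
$$F_0=\sum_i x_i^N,\qquad F_s=F_0+s(F-F_0).$$

In Sections 2 and 3, a quantity is **moderate** if it is at most $(N^m+L+p)^{O(1)}$. The letter $H$ denotes a moderate quantity, which may increase from one occurrence to the next. The number of monomials of degree at most $mN$ is $\binom{mN+m}{m}\le N^{2m}$, which is moderate. We use freely that exact linear algebra over $\mathbb Q(i)$ and $\mathbb Q(i)[s]$ takes polynomial time.

### 2.1 The differential system

We describe the Griffiths–Dwork reduction using Macaulay matrices. A form has **level** $k$ if its degree is $kN-m$. A monomial is **reduced** if all its exponents are at most $N-2$.

Let $\mathcal B$ be the set of exponents of reduced monomials of integer level, and let $r=|\mathcal B|\le N^m$. Their levels $k(\alpha)$ lie in $\{1,\dots,m-1\}$. The involution $\alpha_i\mapsto N-2-\alpha_i$ exchanges levels $k$ and $m-k$.

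Define a linear map $\mathsf M_e(s)$ on forms of degree $e$ as follows. It fixes reduced monomials. It sends any other monomial $x^\alpha$ to $N^{-1}x^\alpha x_i^{1-N}\partial_iF_s$, where $i$ is the first index with $\alpha_i\ge N-1$. Then $\mathsf M_e(s)$ is affine in $s$, and $\mathsf M_e(0)=I$. Put
$$\Delta(s)=\prod_{e=0}^{mN}\det\mathsf M_e(s),\qquad \Sigma=\{s\in\mathbb C:\Delta(s)=0\}.$$
The polynomial $\Delta$ has moderate degree and size, and $\Delta(0)=1$.

For $s\notin\Sigma$, inverting $\mathsf M_e(s)$ writes each form $g$ of degree $e\le mN$ as
$$g=g_{\rm red}+\sum_i a_i\,\partial_iF_s, \tag{1}$$
where $g_{\rm red}$ is a combination of reduced monomials.

Suppose that a linear map $\mathcal I$, defined on forms of integer level, satisfies
$$\mathcal I\Big(\sum_i a_i\,\partial_iF_s\Big)=\mathcal I\Big(\sum_i\partial_ia_i\Big). \tag{2}$$
The form on the right has level one lower, and forms of level one are already reduced. Iterating (1) and (2) therefore gives, for $g$ of level at most $m$,
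$$\mathcal I(g)=\sum_{\alpha\in\mathcal B}b_{g,\alpha}(s)\,\mathcal I(x^\alpha). \tag{3}$$
The row vector $b_g$ does not depend on $\mathcal I$. There are at most $m$ steps, and they invert distinct matrices $\mathsf M_e$. Thus $\Delta b_g$ is polynomial in $s$, and it is computable in moderate time if $g$ has moderate size.

Let $A(s)$ be the $r\times r$ matrix whose row $\alpha$ is $b_g(s)$ for $g=-(F-F_0)x^\alpha$. Our system is
$$y'(s)=A(s)\,y(s). \tag{4}$$

There are no reduced monomials of degree $e=m(N-2)+1$. Applying (1) to each $x_j^e$ shows that $X_s=\{F_s=0\}\subset\mathbb P^{m-1}$ is smooth for $s\notin\Sigma$. For $|s|\le3$, Cramer's rule bounds the coefficients of the resulting $a_i$ by $2^H/|\Delta(s)|$. A unit vector has a coordinate of modulus at least $m^{-1/2}$. Hence the gradient $\partial F_s$ satisfies
$$|\partial F_s(x)|\ge2^{-H}|\Delta(s)|\qquad(x\in\mathbb C^m,\ |x|=1,\ |s|\le3). \tag{5}$$

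### 2.2 Four facts from Hodge theory

The primitive cohomology groups $\mathcal H_s=H^{m-2}_{\rm prim}(X_s,\mathbb C)$ form a polarised variation of Hodge structure over $\mathbb C\setminus\Sigma$. Write $\nabla$ for its flat connection and $\mathcal F^\bullet$ for its Hodge filtration. The pairing $Q(a,b)=\int_{X_s}a\wedge b$ is flat and nondegenerate. It vanishes on $\mathcal F^j\times\mathcal F^{j'}$ if $j+j'>m-2$.

Let $\Omega=\sum_i(-1)^{i-1}x_i\,dx_1\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_m$. For $g$ of level $k$, put
$$[g]_s=(k-1)!\operatorname{Res}\big(g\,\Omega/F_s^k\big)\in\mathcal H_s.$$
The residue is $1/(2\pi i)$ times integration over the circle fibres of the boundary of a tubular neighbourhood of $X_s$.

**(H1) Griffiths' theorem** ([Gr]; [Vo, vol. II, Ch. 6]). For $1\le k\le m-1$, the classes of level $k$ span $\mathcal F^{m-1-k}$. The corresponding graded piece is isomorphic to the degree $kN-m$ part of $\mathbb C[x]/(\partial F_s)$. The map $g\mapsto[g]_s$ satisfies (2), and $\nabla_{\partial/\partial s}[g]_s=-[(F-F_0)g]_s$.

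**(H2) The Hodge norm** ([Vo, vol. I, Chs. 5–6]). The Hodge norm $\|a\|_s$ of $a\in\mathcal H_s$ is the $L^2$ norm of its harmonic representative for the Fubini–Study metric. It is therefore at most the $L^2$ norm of any smooth representative. Also $|Q(a,b)|\le\|a\|_s\|b\|_s$.

**(H3) The Carlson–Griffiths formula** ([CG]; see [Vi] for normalisations). If the levels of $g$ and $g'$ add up to $m$, there is a unique number $c$ with $gg'\equiv c\det\operatorname{Hess}F_s$ modulo $(\partial F_s)$, and
$$Q([g]_s,[g']_s)=\pm(2\pi i)^{m-2}N(N-1)^m\,c.$$

**(H4) The basic estimate** ([Si, §2]; the explicit constant is in [SS, §2]). For a polarised variation of rank $r$ on $0<|t|<1$, the Higgs field $\theta$ satisfies
$$\|\theta_{\partial/\partial t}\|\le\frac{\frac12\binom{r+1}3^{1/2}}{|t|\,\big|\log|t|\big|}.$$

We need the following consequence of (H4). Suppose that the open disc of radius $R$ about $s$ avoids $\Sigma$. Apply (H4) to a punctured disc of radius $R/2$ whose centre is at distance $R/(2e)$ from $s$. This gives $\|\theta_{\partial/\partial s}\|\le2r^{3/2}/R$ at $s$.

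The connection $\nabla-\theta-\theta^*$ preserves the Hodge metric. So every nonzero flat section $v$ satisfies
$$\big|d\log\|v\|_s\big|\le4r^{3/2}|ds|/\operatorname{dist}(s,\Sigma).$$
Integrating along a radius gives
$$\|v\|_s\le e^{3r^{3/2}}\|v\|_{s_0}\qquad\text{if }|s-s_0|\le\tfrac12\operatorname{dist}(s_0,\Sigma). \tag{6}$$

### 2.3 The bound

**Proposition 6.** Let $s_0\in\mathbb Q(i)$ have moderate size and $|s_0|\le2$. Suppose that
$$\rho=\rho(s_0):=\min\{1,\operatorname{dist}(s_0,\Sigma)\}\ge2^{-H}.$$
Let $U(s,s_0)$ be the matrix solution of (4) with $U(s_0,s_0)=I$. Then $\|U(s,s_0)\|\le2^H$ for $|s-s_0|\le\rho/2$.

*Proof.* Put $\omega_\alpha(s)=[x^\alpha]_s$ for $\alpha\in\mathcal B$. By (H1) and (3), these classes span $\mathcal H_s$ for $s\notin\Sigma$. By (H1) at $s=0$, the rank of $\mathcal H$ is $r$. So they form a basis, and $\nabla_{\partial/\partial s}\,\omega=A\omega$. The local solutions of (4) are therefore exactly the functions
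$$y_\alpha(s)=Q(\omega_\alpha(s),v),\qquad v\text{ flat}. \tag{7}$$

*Step 1: $\|\omega_\alpha(s)\|_s\le2^H$ for $|s-s_0|\le\rho/2$.*

On this disc, with the product taken over the roots $\sigma$ of $\Delta$,
$$|\Delta(s)|=\prod_\sigma\frac{|s-\sigma|}{|\sigma|}\ge\prod_\sigma\frac{|s-\sigma|}{3+|s-\sigma|}\ge(\rho/8)^{\deg\Delta}\ge2^{-H}. \tag{8}$$

Let $\widehat X=\{x\in\mathbb C^m:|x|=1,\ F_s(x)=0\}$ and
$$u(x)=\overline{\partial F_s(x)}\big/|\partial F_s(x)|^2.$$
By (5) and (8), $u$ and its first derivatives are bounded by $2^H$ on $\widehat X$. Put $\Theta(x,w)=x+w\,u(x)$. Taylor's formula gives
$$|F_s(\Theta(x,w))-w|\le2^H|w|^2\qquad\text{whenever }|w\,u(x)|\le1.$$
Hence there is $w_0\ge2^{-H}$ such that $|\Theta|\le2$ and $|F_s\circ\Theta|\ge|w|/2$ for $|w|\le w_0$.

For $|\zeta|=1$ we have $\Theta(\zeta x,\zeta^Nw)=\zeta\,\Theta(x,w)$. So $\Theta$ descends to a map from a disc bundle over $X_s$ into $\mathbb P^{m-1}$. Near the zero section it parametrises a tubular neighbourhood, because $dF_s(u)=1$. It sends all points with $0<|w|\le w_0$ into the complement of $X_s$. By homotopy invariance, we may compute residues on the circles $|w|=w_0$.

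On $\widehat X\times\{|w|=w_0\}$, the form
$$\Theta^*\big((k-1)!\,x^\alpha\Omega/F_s^k\big),\qquad k=k(\alpha),$$
has pointwise norm at most $2^H$. Indeed, $\Theta$ and its derivative are bounded by $2^H$, and the denominator has modulus at least $(w_0/2)^k$.

Integrating over $w$ and dividing by $2\pi i$ gives the pullback to $\widehat X$ of a smooth representative of $\omega_\alpha(s)$. The Hopf map $\widehat X\to X_s$ is a Riemannian submersion, so this representative has pointwise norm at most $2^H$. By Wirtinger's theorem, $X_s$ has volume $N\pi^{m-2}/(m-2)!$. Now apply (H2).

*Step 2: the matrix $\mathbf Q=\big(Q(\omega_\alpha(s_0),\omega_\gamma(s_0))\big)_{\alpha,\gamma}$ satisfies $\|\mathbf Q^{-1}\|\le2^H$.*

The matrix is invertible, and its entries vanish when $k(\alpha)+k(\gamma)<m$. Up to sign, its determinant is therefore the product of the determinants of the square blocks with $k(\alpha)+k(\gamma)=m$.

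The entries of these blocks are given by (H3). Each number $c$ there is determined by a linear system of moderate dimension and size over $\mathbb Q(i)$, so it is a Gaussian rational of moderate size. Thus $\det\mathbf Q$ is $(2\pi i)^{(m-2)r}$ times a nonzero Gaussian rational of moderate size. In particular $|\det\mathbf Q|\ge2^{-H}$.

By Step 1 and (H2), every entry of $\mathbf Q$ has modulus at most $2^H$. Cramer's rule proves the claim, since $r$ is moderate.

*Step 3: conclusion.*

Take a solution (7), and write $v=\sum_\gamma c_\gamma\omega_\gamma(s_0)$ at $s_0$. Then $y(s_0)=\mathbf Qc$. Steps 1 and 2 give $\|v\|_{s_0}\le2^H|y(s_0)|$. By (H2), Step 1 and (6),
$$|y_\alpha(s)|\le\|\omega_\alpha(s)\|_s\,\|v\|_s\le2^H|y(s_0)|.\qquad\blacksquare$$

## 3. Homogeneous potentials

**Proposition 7.** Suppose that $\operatorname{Re}F\ge2^{-L}F_0$ on $\mathbb R^m$, and let $g$ be a monomial of integer level at most $m$. Then $\int_{\mathbb R^m}g\,e^{-F}$ can be computed to within $2^{-p}$ in time $(N^m+L+p)^{O(1)}$.

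The complex hypersurface $\{F=0\}$ is allowed to be singular.

*Proof.* For a form $h$, write $I_h(s)=\int_{\mathbb R^m}h\,e^{-F_s}$. On $\mathbb R^m$ we have $|F-F_0|\le2^HF_0$. Therefore $\operatorname{Re}F_s\ge2^{-L-1}F_0$ for $s$ in a complex $2^{-H}$-neighbourhood of $[0,1]$.

On this neighbourhood the integrals are holomorphic, and $I_h'=-I_{(F-F_0)h}$. Integration by parts gives (2). Hence $y=(I_{x^\alpha})_{\alpha\in\mathcal B}$ solves (4), and $I_g=b_g\,y$ outside $\Sigma$.

Comparison with $e^{-2^{-L-1}F_0}$ also gives $|I_g'|\le2^H$. So there is $\eta=2^{-H}$ such that it suffices to compute $I_g(s_*)$ to within $2^{-p-1}$ at any one point with $|s_*-1|\le\eta$.

*The path.* Let $\delta=\deg\Delta$. Since $\Delta(0)=1$, every root has modulus at least some $\sigma_0=2^{-H}$. Consider the $\delta+1$ segments from $0$ to
$$1+i\eta j/(\delta+1),\qquad j=0,\dots,\delta.$$
Their directions differ by at least $\eta/(2\delta+2)$. So each root lies within distance $\vartheta=\sigma_0\eta/(10\delta+10)$ of at most one of them, and some segment stays at distance at least $\vartheta$ from $\Sigma$.

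All roots can be approximated to within $\vartheta/10$ in moderate time [Pa]. We can therefore find a segment $[0,s_*]$ in this family at distance at least $\vartheta/2$ from $\Sigma$.

Bisect it until each piece $[s_j,s_{j+1}]$ has length at most $\tilde\rho(s_j)/8$, where $\tilde\rho$ is $\rho$ computed from the approximate roots. Then $|s_{j+1}-s_j|\le\rho(s_j)/4$. At each scale only $O(\delta+1)$ pieces are split, and there are $O(\log(1/\vartheta))$ scales. So the number $K$ of pieces is moderate, as are the sizes of all the $s_j$.

*The steps.* By Proposition 6 and Cauchy's estimate, the Taylor polynomial of degree $T$ at $s_j$ approximates $U(s_{j+1},s_j)$ to within $2^{H-T}$. Here $H$ does not depend on $T$.

This polynomial can be computed exactly. Expand $\Delta$ and $\Delta A$ at $s_j$ and clear a common denominator, obtaining Gaussian integer coefficients $\Delta_i$ and $A_i$. The Taylor coefficients $U_k$ satisfy $U_0=I$ and
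$$(k+1)\Delta_0U_{k+1}=\sum_{i=0}^kA_iU_{k-i}-\sum_{i=1}^k(k+1-i)\Delta_iU_{k+1-i}.$$
By induction, $k!\,\Delta_0^kU_k$ has Gaussian integer entries of bit length polynomial in $k$ and $H$.

The product of the $K$ approximations differs from the true transition matrix by at most $K2^{(H+1)K}2^{H-T}$, for $T\ge H$. By (8), $|b_g(s_*)|\le2^H$. Finally,
$$y_\alpha(0)=\prod_i\frac2N\,\Gamma\Big(\frac{\alpha_i+1}N\Big)$$
if all $\alpha_i$ are even, and $y_\alpha(0)=0$ otherwise. These values are at most $2^H$ and are computable in polynomial time. A moderate $T$ and a moderate number of digits of $y(0)$ thus give the required accuracy. $\blacksquare$

## 4. Polynomial potentials and volumes

We use the Remez inequality of Brudnyi and Ganzburg [BG]. For a polynomial $g$ of degree at most $D$ and a measurable set $E\subset[-1,1]^d$ of positive volume,
$$\sup_{[-1,1]^d}|g|\le\big(4d\,2^d/\operatorname{vol}E\big)^D\sup_E|g|.$$
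A nonzero integer polynomial of degree at most $D$ is nonzero at some point of $\{0,1/D,\dots,1\}^d$, and has modulus at least $D^{-D}$ there. For such $g$ it follows that
$$\operatorname{vol}\{x\in[-1,1]^d:|g(x)|\le\eta\}\le4dD\,2^d\eta^{1/D}. \tag{9}$$

**Proposition 8.** Let $P$ and $S$ be as in Theorems 4 and 5, with $J\ge0$ and $P\ge0$ on the cube. Then $\int_Se^{-P}$ can be computed to within $2^{-p}$ in time $D^{O(d+J)}(L+p)^{O(1)}$.

*Proof.* In this proof, "moderate" and $H$ refer to the stated time bound. By adding a dummy variable, we may assume that $d$ is odd. Discard zero constraints and append the $d$ constraints $1-x_i^2$, so that there are $J'\le J+d$ in all. Let $A_*\le2^H$ be a positive integer that bounds the sum of the moduli of the coefficients of $P$ and of each $g_j$.

*Step 1: removing the constraints.* Let $\Lambda\ge2^DA_*$ be an integer. Introduce variables $y_j\in\mathbb R^2$ and put
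$$E(x,y)=\sum_{j=1}^{J'}\big(\Lambda(|y_j|^2-g_j(x))\big)^{2D},\qquad W=P+1+E.$$
Let $u=\max\{0,\|x\|_\infty-1\}$. Comparing $x$ with the nearest point of the cube gives
$$P(x)\ge-A_*\big((1+u)^D-1\big)\ge-\max\{\Lambda u,(\Lambda u)^D\}\ge-1-\tfrac12(\Lambda u)^{2D}. \tag{10}$$
The constraints $1-x_i^2$ give $E\ge(\Lambda u)^{2D}$. Hence $W\ge E/2\ge0$ everywhere.

Let $c=2\Gamma(1+1/(2D))$ and $\psi(a)=c^{-1}\int_{-\infty}^ae^{-v^{2D}}dv$. This is a distribution function, and $\psi(-a)=1-\psi(a)\le e^{-a^{2D}}$ for $a\ge0$. Polar coordinates in each $y_j$ give
$$e\,\Big(\frac\Lambda{\pi c}\Big)^{J'}\int e^{-W}dx\,dy=\int_{\mathbb R^d}e^{-P}\prod_j\psi(\Lambda g_j)\,dx. \tag{11}$$

We compare the right side with $\int_Se^{-P}$ on three regions.

- Outside the cube, (10) bounds the integrand by $\exp(1-\frac12(\Lambda u)^{2D})$. This region contributes at most $2^H/\Lambda$.
- At points of the cube where every $|g_j|\ge\Lambda^{-1/2}$, the integrand differs from $e^{-P}\mathbf 1_S$ by at most $J'e^{-\Lambda}$.
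- The rest of the cube has volume at most $2^H\Lambda^{-1/(2D)}$ by (9), and both integrands lie in $[0,1]$ there.

The quantities $H$ here do not depend on $\Lambda$. So some $\Lambda$ of moderate size makes the total error at most $2^{-p-1}$. It remains to compute $\int e^{-W}$ to a moderate number of bits.

*Step 2: making the potential coercive.* Write $z=(x,y)\in\mathbb R^k$, where $k=d+2J'$. Put $m=k+1$ and $N=2D^2$. Both are even and at least $4$. Also $\deg W\le N$, and $N^m$ is moderate.

If $W\le w$, then $\big||y_j|^2-g_j(x)\big|\le1+w$ for all $j$. This gives first $x_i^2\le2+w$, and then $\|z\|_\infty\le2A_*(2+w)^D$. Therefore
$$\int\sum_iz_i^N\,e^{-W}dz\le\sum_{w=1}^\infty e^{1-w}\,m\big(4A_*(2+w)^D\big)^{N+m}\le2^H.$$
Replacing $W$ by $\widetilde W=W+\mu\sum_iz_i^N$, with $0<\mu\le1$, thus changes the integral by at most $2^H\mu$. Choose $\mu=2^{-H}$ small enough for the required precision.

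*Step 3: passing to rational integrals.* For $t\notin(-\infty,0]$, put
$$G(t)=\int_{\mathbb R^k}(\widetilde W+t)^{-k}dz.$$
We have $G(1)\le\big(\int_{\mathbb R}(1+\mu v^N)^{-1}dv\big)^k\le2^H$. If $\operatorname{dist}(t,(-\infty,0])\ge\frac12$ and $w\ge0$, then $1+w\le(2|t|+3)|w+t|$. For these $t$,
$$|G(t)|\le2^H(2|t|+3)^k. \tag{12}$$

Let $\mathcal C$ be the positively oriented boundary of the half-strip $\{\operatorname{Re}t\le1,\ |\operatorname{Im}t|\le1\}$. The residue theorem and Fubini's theorem give
$$\int e^{-\widetilde W}dz=\frac{(k-1)!}{2\pi i}\int_{\mathcal C}e^tG(t)\,dt.$$
By (12), we may truncate the contour at a moderate integer distance from the origin.

Cut the remaining contour into segments of length $1/16$. The integrand is holomorphic and bounded by $2^H$ within distance $\frac12$ of each segment. By Hermite's error formula, interpolation at $T$ equally spaced points of a segment has error at most $2^{H-T}$. The integrals of the Lagrange basis polynomials are Gaussian rationals of size polynomial in $T$.

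So it suffices to compute $G(t)$, to a moderate number of bits, at a moderate number of points $t\in\mathcal C\cap\mathbb Q(i)$ of moderate size.

*Step 4: homogenising.* For $t=a+ib\in\mathcal C$, put $\lambda=1+i(a-1)b$. Since $a=1$ or $b^2=1$, we have $\operatorname{Re}\lambda=\operatorname{Re}(\lambda t)=1$. The form
$$F(z_0,z)=\lambda z_0^N\big(\widetilde W(z/z_0)+t\big)$$
has degree $N$ and moderate size. It satisfies $\operatorname{Re}F\ge\mu\sum_{i=0}^kz_i^N$ on $\mathbb R^m$. Substituting $z=z_0z'$ and integrating over $z_0$ gives
$$\int_{\mathbb R^m}z_0^{kN-m}e^{-F}=\frac{2(k-1)!}N\,\lambda^{-k}G(t).$$
Proposition 7 computes the left side. $\blacksquare$

**Proof of Theorem 4.** Let $A_*$ be as above. The inequality $\min_{[-1,1]^d}P\le c$ holds exactly when
$$(P(x)-c+w^2)^2+\sum_i(x_i^2+y_i^2-1)^2$$
has a real zero. For an integer $c$ with $|c|\le A_*+1$, this can be decided in time $D^{O(d)}L^{O(1)}$ [Re]. By bisection, find an integer $c$ with $0\le\min(P-c)\le1$.

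On the cube, $\sum_i|\partial_iP|\le DA_*$. Hence $Z(P-c)\ge e^{-2}(DA_*)^{-d}$. The absolute error in Proposition 8, with $J=0$, therefore gives relative error for $Z(P-c)$. This computes $\log Z(P)=\log Z(P-c)-c$. After an affine change of variables, the same algorithm computes the logarithm of the mass of any dyadic box.

For sampling we use the standard reduction to counting [JVV]. Let $\varepsilon=2^{-p}$. Halve the coordinates cyclically for $T=d\lceil\log_2(4DA_*/\varepsilon)\rceil$ steps. Then $P$ oscillates by at most $\varepsilon/2$ on each final box.

At each step, compute the log-masses of the two halves to within $\eta=\varepsilon/(CT)$, where $C$ is a large absolute constant. The half with the smaller computed mass has true conditional probability $w\le2/3$. Compute a number $\tilde w=u2^{-v}$ with $|\log(\tilde w/w)|=O(\eta)$, where $u$ and $v$ are integers of polynomial bit length. Then also $|\log((1-\tilde w)/(1-w))|=O(\eta)$.

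Choose that half with probability $\tilde w$, by comparing fair bits with the binary expansion of $\tilde w$. This uses two bits on average, however large $v$ is.

Each final box is reached with a probability within a factor $e^{\pm\varepsilon/2}$ of its true probability. So the output density is within a factor $e^{\pm\varepsilon}$ of $\pi_P$. Its logarithm at any point is obtained by following the branch that contains the point. $\blacksquare$

**Proof of Theorem 5.** The first bound is Proposition 8 with $P=0$. For the second we use a variant of Newman's rational approximation [Ne]. Discard zero constraints, and put
$$\phi(t)=\prod_{j=-b}^b(t+2^j)^b,\qquad\chi(t)=\frac{\phi(t)^2}{\phi(t)^2+\phi(-t)^2}\in[0,1].$$
For $2^{-b}\le t\le2^b$, every ratio $|2^j-t|/(2^j+t)$ is at most $1$, and one of them is at most $1/3$. Thus $|\chi(t)-\mathbf 1_{t>0}|\le9^{-b}$ for $2^{-b}\le|t|\le2^b$.

Let $R=\prod_j\chi(g_j)$. By (9), some $b=(d+J+D+L+p)^{O(1)}$ gives
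$$\Big|\int_{[-1,1]^d}R-\operatorname{vol}S\Big|\le2^{-p-1}.$$
The set $\{(x,u)\in[-1,1]^{d+1}:u\le R(x)\}$ has volume $2^d+\int R$. The denominator of $R$ is positive, so this set is defined by a single polynomial inequality of degree and size $(d+J+D+L+p)^{O(1)}$. Apply the first bound. $\blacksquare$

## 5. Potentials given by evaluations

We interpolate the potential rather than the density, as in [HB]. If $\|V-P\|_\infty\le\eta$, then
$$|\log Z(V)-\log Z(P)|\le\eta,\qquad|\log(\pi_V/\pi_P)|\le2\eta. \tag{13}$$

**Proof of Theorem 1(a).** The Bernstein ellipse with parameter $1+\tau$ lies in the $\tau$-neighbourhood of $[-1,1]$. By Cauchy's estimate, the tensor Chebyshev coefficients of $V$ satisfy $|c_\alpha|\le2^dB(1+\tau)^{-|\alpha|}$.

Interpolate on the tensor Chebyshev grid with $D+1$ points per coordinate. By aliasing, the interpolant of each tensor Chebyshev polynomial is bounded by $1$. The error is therefore at most
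$$2\sum_{\max_i\alpha_i>D}|c_\alpha|\le2dB\,(4/\tau)^d(1+\tau)^{-D}.$$
This is at most $\varepsilon/8$ for some $D=O(\ell)$.

The map from grid values to monomial coefficients has norm $2^{O(dD)}$, and $|\partial_iV|\le B/\tau$. Working with nodes, values and coefficients to $\ell^{O(1)}$ bits thus gives a rational polynomial $P$ with $\|V-P\|_\infty\le\varepsilon/4$. It has size $\ell^{O(1)}$ and total degree at most $dD=O(\ell^2)$. Apply Theorem 4 with accuracy $\varepsilon/2$, and use (13). $\blacksquare$

**Proof of Corollary 2.** Put $\ell=d+K+\log(n/\varepsilon)$ and $V_0=n(\Phi_n-\inf\Phi_n)\ge0$. By condition 1 with $R=2K$ and Cauchy's estimate, $V_0\le K+1$ on a cube about $x_0$ of side $\exp(-\ell^{O_a(1)})$. Hence
$$Z':=\int e^{-V_0}d\pi_0\ge\exp(-\ell^{O_a(1)}).$$

Let $\gamma=\mathcal N(0,2I)$. Then
$$\pi_n(x)/\gamma(x)\le2^{d/2}e^{-|x|^2/4}/Z'.$$
This is at most $\varepsilon/4$ outside $[-R,R]^d$, for an integer $R=\ell^{O_a(1)}$.

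Apply Theorem 1(a) with accuracy $\varepsilon/2$ to
$$V(u)=n\Phi_n(Ru)+\tfrac12R^2\sum_iu_i^2.$$
Here $\tau=R^{-a-1}$ and $\log B=\ell^{O_a(1)}$. After rescaling we obtain a density $\nu'$ on $[-R,R]^d$ with $\nu'\ge e^{-\varepsilon/2}\pi_n$ there. Put
$$\nu=(1-\varepsilon/4)\,\nu'+(\varepsilon/4)\,\gamma.$$
Then $\nu\ge e^{-\varepsilon}\pi_n$ inside the box and $\nu\ge\pi_n$ outside it. The box carries $\pi_n$-mass at least $1-\varepsilon/4$, so the computed integral also gives $\log Z_n$ to within $\varepsilon$. $\blacksquare$

**Proof of Theorem 3.** Let $j$ be the largest integer with $(q2^j)^d\le M$. Split the cube into $2^{jd}$ dyadic cells of side $h\le4qM^{-1/d}$.

On each cell, in rescaled coordinates, interpolate $V$ on an equally spaced tensor grid of $q^d$ points. Then delete all monomials of total degree at least $q$. This linear operator has norm $O_{q,d}(1)$ and reproduces polynomials of total degree less than $q$. By Taylor's theorem, its error is $O_{q,d}(Bh^q)$.

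Rounding the values to within $M^{-q/d}$ preserves this bound and gives polynomials of size $(qd\log(BM))^{O(1)}$. Use Theorem 4 to compute the log-mass of each cell. From these, compute and store the log-masses of all larger boxes in the bisection tree.

Run the bisection sampler with accuracy $M^{-q/d}$. It uses the stored values until it reaches a cell, and Theorem 4 inside the cell. The time bounds follow, and (13) gives the error bound. $\blacksquare$

## 6. The lower bound

**Proof of Theorem 1(b).** An analytic function cannot contain a compactly supported bump, so we hide a peak in Gaussian noise. The final averaging argument follows Arias-Castro, Candès and Davenport [ACD].

Let $r=(2D+1)^d$, and let $x_1,\dots,x_r$ be the points of the grid $\frac2{2D+1}\{-D,\dots,D\}^d$. The real trigonometric polynomials
$$\phi_j(x)=\frac1r\sum_{k\in\mathbb Z^d,\ \|k\|_\infty\le D}e^{i\pi k\cdot(x-x_j)}$$
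satisfy $\phi_j(x_j)=1$ and $\sum_j\phi_j^2\equiv1$. The sets $E_j=\{\phi_j>3/4\}$ are therefore disjoint.

Let $\xi=\sum_j\xi_j\phi_j$, with independent standard Gaussian coefficients. Each value $\xi(x)$ is standard Gaussian. By Bernstein's inequality, $\|\xi\|_\infty$ is at most twice the maximum of $|\xi|$ on a grid of $O_d(r)$ points. So for a suitable $\kappa=C_d\sqrt{\log r}$, the event $\|\xi\|_\infty\le\kappa/20$ has probability at least $0.99$. Put
$$V_0=-r\xi,\qquad V_j=-r(\xi+\kappa\phi_j).$$

On this event, $|V_j|\le2r\kappa$ on $\mathbb R^d$. Hence $|V_j|\le2r\kappa\,e^{\pi dD}$ when all $|\operatorname{Im}z_i|\le1$. Taking $D=\lfloor c_d'\log B\rfloor$ with $c_d'$ small ensures that $V_j\in\mathcal A(\tau,B)$.

On the same event, $-V_j\le0.8r\kappa$ outside $E_j$. Bernstein's inequality also gives $\phi_j\ge0.95$, and so $-V_j\ge0.9r\kappa$, on a cube about $x_j$ of volume $\Omega_d(1/r)$. Thus $\pi_{V_j}(E_j)\ge0.99$ for large $B$.

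Consider a successful algorithm using at most $M$ evaluations. On inputs outside the class, stop it after $M$ evaluations and let its output be arbitrary. Let $\mathbb P_j$ be the joint law of its random seed, its observations and its output $X$ on input $V_j$. Then
$$\mathbb P_j(X\in E_j)\ge0.99\cdot0.49>0.48\qquad(1\le j\le r).$$

Each evaluation is a linear measurement of the vector $(\xi_i)_i+\kappa e_j$. By Gram–Schmidt, the measurements are equivalent to measurements along adaptively chosen orthonormal vectors $u_1,u_2,\dots$, at most $M$ in number. Given the past, the $t$-th answer has law $\mathcal N(\kappa\langle u_t,e_j\rangle,1)$ under $\mathbb P_j$, and law $\mathcal N(0,1)$ under $\mathbb P_0$. The chain rule gives
$$\sum_{j=1}^r\mathrm{KL}(\mathbb P_0\|\mathbb P_j)=\frac{\kappa^2}2\,\mathbb E_0\sum_t\sum_j\langle u_t,e_j\rangle^2\le\frac{\kappa^2M}2.$$
The sets $E_j$ are disjoint. Pinsker's and Jensen's inequalities therefore give
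$$0.48<\frac1r\sum_j\mathbb P_j(X\in E_j)\le\frac1r+\sqrt{\frac{\kappa^2M}{4r}}.$$
Hence $M=\Omega_d(r/\log r)=\Omega_d\big((\log B)^d/\log\log B\big)$. $\blacksquare$
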